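# A log log bound for circular Fourier sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the circular partial Fourier sums of every $f\in L^2(\mathbb T^2)$ are $o((\log\log r)^3)$ almost everywhere. They converge almost everywhere if $\sum|\hat f(n)|^2(\log\log(|n|+100))^6<\infty$. The same holds for Fourier integrals on $\mathbb R^2$. The previous bounds, $o(\log r)$ and $\log^2|n|$, came from the Menshov–Rademacher theorem. In particular, the Kolmogorov–Seliverstov–Plessner theorem holds for circular sums.

## 1. Introduction

For $f$ in $L^2(\mathbb T^2)$ or $L^2(\mathbb R^2)$, let
$$S_rf(x)=\sum_{|n|<r}\hat f(n)e^{2\pi i n\cdot x}\qquad\text{or}\qquad S_rf(x)=\int_{|\xi|<r}\hat f(\xi)e^{2\pi i \xi\cdot x}\,d\xi .$$
A nondecreasing function $W$ is a *Weyl multiplier* if $S_rf\to f$ a.e. whenever $W(|\cdot|)^{1/2}\hat f$ is square summable, respectively square integrable. Luzin's problem for circular sums asks whether $W=1$ is a Weyl multiplier. It is a long-standing open problem; see [1], and [8] for background.

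**Previous results.** The Menshov–Rademacher theorem holds for every orthogonal system. On $\mathbb T^2$ it gives the Weyl multiplier $\log^2 r$ and the bound $S_rf=o(\log r)$ a.e. Carbery and Soria [3] obtained the multiplier $\log^2r$ for Fourier integrals. Later work extended this condition to other spectral expansions; see Chen, Duong and Yan [5] and their references.

In one dimension, Kolmogorov, Seliverstov and Plessner lowered $\log^2r$ to $\log r$ in the 1920s [13, Ch. XIII], and Carleson [4] removed the weight. For circular sums, to my knowledge, it has remained open whether $\log r$, or indeed any $W=o(\log^2r)$, is a Weyl multiplier. We settle this question with a much smaller weight.

**Theorem 1.** Let $M\ge100$. Suppose $\mathcal E\subset(0,\infty)$ satisfies $r'/r\ge1+1/M$ for all $r<r'$ in $\mathcal E$. Then, with an absolute constant $C$,
$$\Big\|\sup_{r\in\mathcal E}|S_rf|\Big\|_{L^{2,\infty}(\mathbb R^2)}\le C(\log\log M)^3\|f\|_{L^2(\mathbb R^2)}.$$

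**Theorem 2.** On both $\mathbb T^2$ and $\mathbb R^2$:

(a) every $f\in L^2$ satisfies $S_rf(x)=o((\log\log r)^3)$ a.e. as $r\to\infty$;

(b) $(\log\log(r+100))^6$ is a Weyl multiplier.

We do not remove the iterated logarithm, so Luzin's problem itself remains open.

**Method and credit.** Related ideas appear in the paper of Córdoba and Latorre [7]. They take the $L^2$ norm in the angular variable first. Angular orthogonality then turns a radial multiplier into a family of one-dimensional operators, which they treat by integration by parts in the radius. They also prove a local $L^4$ estimate, using a band-limited cutoff and the Fefferman–Córdoba observation [9] that sums of pairs of pieces of a circle have bounded overlap.

We use a version of this $L^4$ argument, and our angular orthogonality resembles theirs, with sectors in place of spherical harmonics. Consider the set where the maximizing radius lies in a given interval.

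- On tubes where this set has low density, the $L^4$ argument gives a gain (Lemma 5). This lemma is related to a weighted estimate of Carbery, Iliopoulou and Wang [2], but it loses only a logarithm.
- By Córdoba's maximal theorem, the remaining tubes through a typical point involve only $(\log M)^{O(1)}$ radial intervals. Local angular orthogonality (Lemmas 6 and 7) lets us run a Menshov–Rademacher argument on these intervals alone, although they depend on the point.

The sorting by a counting function is modelled on Fefferman's proof of Carleson's theorem [10]. We also use random grids as in [11] and a Whitney decomposition as in [12].

Besides the Hardy–Littlewood maximal theorem, we use two known results.

**(MR)** [13, Ch. XIII]. If $u_1,\dots,u_n$ are orthogonal, then $\|\max_{j\le n}|\sum_{i\le j}u_i|\|_2\lesssim\log(n+1)\|\sum_i u_i\|_2$.

**(C)** [6]. Let $a>0$ and $n\ge1$. Let $\mathcal K_{a,n}u(x)$ be the supremum of the averages of $|u|$ over all $a\times na$ rectangles centred at $x$. Then $\|\mathcal K_{a,n}u\|_2^2\lesssim\log(2n)\|u\|_2^2$.

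All implicit constants are absolute. A function has *spectrum in* a set if its Fourier transform vanishes outside that set.

## 2. Reduction to a tree of cells

Fix a sufficiently large integer $K$, and numbers $\rho_0\in[1/2,1]$ and $\theta_0\in\mathbb R$. For $0\le k\le K$, divide $\omega_0=[\rho_0,\rho_0+1)$ into half-open *radial intervals* of length $4^{-k}$. Divide $[\theta_0,\theta_0+1)$ into half-open *arcs* of length $2^{-k}$. We call $k$ their *level*.

A *cell* of level $k=k(R)$ is a set
$$R=\{\rho e^{i\theta}:\rho\in\omega_R,\ \theta\in\tau_R\},$$
where $\omega_R$ is a radial interval and $\tau_R$ is an arc, both of level $k$. The cells form a tree with root $R_0$. Parents are denoted by $R^\uparrow$ and $\omega^\uparrow$. Define $f_R$ by $\widehat{f_R}=1_R\hat f$.

Let $e_R$ be the unit vector at the centre of $\tau_R$. Define the dual norms
$$|x|_R=|(4^{-k}x\cdot e_R,\ 2^{-k}x\cdot e_R^\perp)|,\qquad |\zeta|_R^*=|(4^{k}\zeta\cdot e_R,\ 2^{k}\zeta\cdot e_R^\perp)|.$$
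If $Q\subseteq R$, the angle between $e_Q$ and $e_R$ is at most $2^{-k(R)}$. Hence
$$|x|_Q\le2|x|_R,\qquad|\zeta|_R^*\le2|\zeta|_Q^*\qquad(Q\subseteq R).\tag{1}$$
The norms of a cell and of its parent are comparable, and $|x|_R\le2^{-k(R)}|x|$.

Let $Z$ be the set of $\rho e^{i\theta}\in R_0$ such that, for all $0\le k\le K$,
$$\operatorname{dist}(\rho-\rho_0,4^{-k}\mathbb Z)\ge K^{-3}4^{-k},\qquad\operatorname{dist}(\theta-\theta_0,2^{-k}\mathbb Z)\ge K^{-3}2^{-k}.$$
Put $\mathcal G=(\rho_0+4^{-K}\mathbb Z)\cap\omega_0$.

**Proposition 3.** If $f\in L^2(\mathbb R^2)$ has spectrum in $Z$, then
$$\Big\|\max_{p\in\mathcal G}|S_pf|\Big\|_{2,\infty}\lesssim(\log K)^3\|f\|_2.$$

*Proof of Theorem 1 from Proposition 3.* Choose a large $K\lesssim\log M$ with $4^K\ge M$. Suppose first that $f$ has spectrum in $\{1\le\rho<3/2,\ 0\le\theta<1/2\}$.

Choose $(\rho_0,\theta_0)$ uniformly in $[1/2,1]\times[-1/2,0]$. Each point of the spectrum lies in $R_0$, and lies outside $Z$ with probability $O(K^{-2})$. So for some choice, the part of $f$ with spectrum outside $Z$ has norm $O(K^{-1})\|f\|_2$. For this part (MR) loses only $O(K)$. The conclusion of Proposition 3 therefore holds for $f$.

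For $r\in\mathcal E\cap[1,3/2)$, let $p(r)$ be the largest point of $\mathcal G$ not exceeding $r$. The intervals $[p(r),r)$ are disjoint, so $\sum_r\|S_rf-S_{p(r)}f\|_2^2\le\|f\|_2^2$. This proves the theorem for such $f$. By rotations and dilations, it holds whenever the spectrum lies in one annulus $\mu_j\le|\xi|<\mu_{j+1}$, where $\mu_j=(3/2)^j$.

For general $f$, let $f_j$ be its piece in the $j$-th annulus. Then
$$\sup_{r\in\mathcal E}|S_rf|\le\sup_j|S_{\mu_j}f|+\sup_j\sup_{r\in\mathcal E}|S_rf_j|.$$
For the second term, sum the distributional inequalities and use $\sum_j\|f_j\|_2^2=\|f\|_2^2$. The first term is bounded on $L^2$. Indeed, compare $S_{\mu_j}$ with the multiplier $\chi(\xi/\mu_j)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. The smooth means are controlled by the Hardy–Littlewood maximal function, and the square function of the differences is bounded by Plancherel's theorem. ∎

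## 3. Two lemmas

For a finite sequence $z$, put $\|z\|_V^2=\sup_{i_0<i_1<\cdots}\sum_l|z_{i_{l+1}}-z_{i_l}|^2$. Bisect $\{0,\dots,n\}$ repeatedly into consecutive parts whose sizes differ by at most one. This gives a tree $\mathcal D_n$ of *blocks*, of depth $O(\log(n+2))$.

**Lemma 4.** Let $z=(z_k)_{k=0}^n$ and $u=(u_k)_{k=0}^n$ be complex sequences.

(a) We have
$$\|z\|_V^2\lesssim\log(n+2)\sum_{i<j}\frac{|z_i-z_j|^2}{(j-i)^2}.$$

(b) If $l\ge0$ and $z_k=0$ for $k\le l$, then
$$\Big|\sum_ku_k\overline{z_k}\Big|^2\lesssim\log(n+2)\,\|z\|_V^2\sum_{I\in\mathcal D_n,\ \min I>l}\Big|\sum_{k\in I}u_k\Big|^2 .$$

*Proof.* (a) Let $\Delta_I$ be the difference between the averages of $z$ over a block $I$ and over its parent. If $I'$ is the sibling of $I$, then
$$|\Delta_I|^2\lesssim\sum_{i\in I,\,j\in I'}\frac{|z_i-z_j|^2}{(j-i)^2}.$$
Each pair $i<j$ is separated by exactly one pair of siblings. So $\sum_I|\Delta_I|^2$ is at most a constant times the double sum in (a).

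Next, $|z_i-z_j|\le\sum|\Delta_I|$, summed over the $O(\log(n+2))$ blocks containing exactly one of $i,j$. Along an increasing sequence of indices, each block occurs at most twice. Apply Cauchy–Schwarz.

(b) Write $z_k=\sum_{j<k}(z_{j+1}-z_j)$. Group the pairs $j<k$ by the siblings $I'<I$ that separate them. This gives
$$\sum_ku_k\overline{z_k}=\sum_{\text{siblings }I'<I}\Big(\sum_{k\in I}u_k\Big)\overline{(z_{\min I}-z_{\min I'})}.$$
The last factor vanishes unless $\min I>l$. At each depth, the squared moduli of these factors sum to at most $\|z\|_V^2$. Apply Cauchy–Schwarz. ∎

The next lemma is where curvature is used. Put $v_R(x)=8^{-k(R)}(1+|x|_R)^{-10}$.

**Lemma 5.** Fix a radial interval $\omega$ of level $k$. For each cell $R$ with $\omega_R=\omega$, let $F_R\in L^2$ have spectrum in $R$. Then for every measurable set $Y$,
$$\int_Y\Big|\sum_RF_R\Big|^2\lesssim(k+1)\sum_R\|F_R\|_2\Big(\int|F_R|^2\,(1_Y*v_R)\Big)^{1/2}.$$

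*Proof.* Put $\rho=\inf\omega$ and $\xi_R=\rho e_R$. Then $|\xi-\xi_R|_R^*\lesssim1$ on $R$. So $F_R$ is reproduced by a convolution kernel that is $O(v_R)$, and
$$|F_R|^2\lesssim|F_R|^2*v_R.\tag{2}$$
Expand the square. Pairs with equal or adjacent arcs contribute $O(\sum_R\int_Y|F_R|^2)$, which is acceptable by (2).

Every other pair of arcs lies in a unique pair $(\sigma,\sigma')$ of nonadjacent arcs of equal length with adjacent parents. Each $\tau_R$ is involved in $O(k+1)$ such pairs. Fix one, with $|\sigma|=|\sigma'|=s\ge2^{-k}$, and put $F_\sigma=\sum_{\tau_R\subseteq\sigma}F_R$. For the rest of the proof, $\tau_R\subseteq\sigma\cup\sigma'$.

Tile the plane by $2^ks^{-1}\times2^k$ rectangles $T$, with long side in the central direction of $\sigma$. Let $T^*$ be the dual $s2^{-k}\times2^{-k}$ rectangle centred at $0$. Let $\psi_T$ be affine copies of one Schwartz function, with $|\psi_T|\ge1$ on $T$ and spectrum in $T^*$. Then $\psi_TF_R$ has spectrum in $\xi_R+CT^*$.

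The sets $\xi_R+\xi_{R'}+2CT^*$, with $\tau_R\subseteq\sigma$ and $\tau_{R'}\subseteq\sigma'$, have bounded overlap. To see this, write
$$\rho e^{i\theta}+\rho e^{i\theta'}=2\rho\cos\tfrac{\theta-\theta'}2\;e^{i(\theta+\theta')/2}.$$
Adding an element of $2CT^*$ changes the argument by $O(2^{-k})$ and the modulus by $O(s2^{-k})$. Also, $\theta-\theta'$ has fixed sign and size comparable to $s$. So a point of the set determines both $\theta+\theta'$ and $\theta-\theta'$ up to $O(2^{-k})$.

Plancherel's theorem and Bernstein's inequality now give
$$\int_T|F_\sigma F_{\sigma'}|^2\lesssim\sum_{R,R'}\|\psi_TF_R\cdot\psi_TF_{R'}\|_2^2\lesssim|T|^{-1}\Big(\sum_R\|\psi_TF_R\|_2^2\Big)^2 .$$
Put $\delta_T=|Y\cap T|/|T|$. Using Cauchy–Schwarz twice, and $\sum_T|\psi_T|^2\lesssim1$, we get
$$\int_Y|F_\sigma F_{\sigma'}|\lesssim\sum_{R,T}\delta_T^{1/2}\|\psi_TF_R\|_2^2\lesssim\sum_R\|F_R\|_2\Big(\int|F_R|^2\sum_T\delta_T|\psi_T|^2\Big)^{1/2}.$$

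Let $|\cdot|_T$ be the norm whose unit ball is the centred translate of $T$, and let $v(x)=|T|^{-1}(1+|x|_T)^{-20}$. Then $\sum_T\delta_T|\psi_T|^2\lesssim1_Y*v$. Since $|x|_R\lesssim|x|_T$, we have $v*v_R\lesssim v_R$. By (2), the last integral is therefore $O(\int|F_R|^2(1_Y*v_R))$. Sum over $(\sigma,\sigma')$. ∎

## 4. Setting up the proof of Proposition 3

Let $f$ have spectrum in $Z$, with $\|f\|_2=1$. Let $E\subset\mathbb R^2$ have finite positive measure, and let $N:E\to\mathcal G$ be measurable. We will find $E'\subseteq E$ with $|E'|\ge|E|/2$ such that
$$\Lambda:=\int_E S_{N(x)}f(x)\overline{g(x)}\,dx=O((\log K)^3)\tag{3}$$
for all $g$ vanishing outside $E'$ with $\|g\|_2=1$.

This suffices. Take $E=\{\max_p|S_pf|>\alpha\}$ and let $N$ be a maximizing radius. Then (3) gives $\alpha|E'|^{1/2}\lesssim(\log K)^3$.

For an interval $J$, write $E_J=\{x\in E:N(x)\in J\}$ and $g_J=g1_{E_J}$. Set
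$$D=K^7,\qquad H=K^{11}.$$

### 4.1. Localized projections

Call a quantity *negligible* if it is $O(e^{-cK^2})$ for an absolute $c>0$. Write $u\approx v$ if $\|u-v\|_2$ is negligible. All sums over cells and intervals have $2^{O(K)}$ terms, so they preserve negligible errors. Below, spatial supports are exact, while spectral supports hold up to negligible errors.

Let $G(y)=e^{-\pi|y|^2/K^{12}}$. The probability densities $K^{-12}G$ and $\hat G$ have mass $e^{-\pi K^2}$ outside the discs of radii $D$ and $K^{-5}$, respectively. We use this in two ways.

First, let $\phi$ be $G1_{|y|\le D}$, normalized to have integral $1$. It is negligibly close in $L^1$ to a function with spectrum in $\{|\zeta|\le2K^{-5}\}$. Indeed, a smooth truncation of $K^{-12}\hat G$ makes a negligible error in the Sobolev space $W^{2,2}$, and this controls the $L^1$ norm of the inverse transform. Let $\phi_R$ be the corresponding probability density in the coordinates defining $|\cdot|_R$. It is supported in $\{|x|_R\le D\}$.

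Second, let $\Omega$ lie in a disc of radius $2^{O(K)}$, and let $\Omega'$ be its $K^{-5}$-neighbourhood. Consider the kernel $G1_{|y|\le D}\,(1_{\Omega'})^\vee$. Up to a uniformly negligible error, its multiplier takes values in $[0,1]$, equals $1$ on $\Omega$, and vanishes outside the $2K^{-5}$-neighbourhood of $\Omega$.

Put $Z_R=(Z\cap R)+\{|\zeta|_R^*\le K^{-4}\}$. Apply the second construction in the coordinates defining $|\cdot|_R$, and also in the coordinates $2^{-k(R)}x$. Because of the margin $K^{-3}$ in the definition of $Z$, we obtain the following convolution operators.

- $\Pi_R$ has kernel supported in $\{|x|_R\le D\}$. Up to a negligible error, its multiplier is $1$ on $Z_R$ and $0$ outside $R$.
- $\Gamma_R$ depends only on $\tau_R$ and has kernel supported in $\{|x|\le D2^{k(R)}\}\subseteq\{|x|_R\le D\}$. Up to a negligible error, its multiplier is $1$ on every $Z_{R'}$ with $\tau_{R'}=\tau_R$, and $0$ outside the sector $\{\arg\xi\in\tau_R\}$.

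Both have norm at most $2$ on $L^2$.

Call a function $\alpha$ with $|\alpha|\le1$ *$R$-smooth* if it is negligibly close in $L^\infty$ to a function with spectrum in $\{|\zeta|_R^*\lesssim K^{-5}\}$. The functions $1_Y*\phi_R$ are $R$-smooth, and so are products of boundedly many $R$-smooth functions. An $R$-smooth function is also smooth for every ancestor of $R$, by (1), and for every child of $R$.

If $Q\subseteq P$ and $\alpha$ is $P$-smooth, then $\alpha f_Q$ is negligibly close to a function with spectrum in $Z_P\subseteq P$. Hence
$$\alpha f_Q\approx\Pi_P(\alpha f_Q)\approx\Pi_P^*(\alpha f_Q)\approx\Gamma_P^*(\alpha f_Q).\tag{4}$$

### 4.2. Counting functions and the set $E'$

Let $w_R(x)=8^{-k(R)}(1+|x|_R/H)^{-10}$, and define
$$d_R=\big(K^6\,1_{E_{\omega_R}}*w_R\big)^2,$$
$$b_R=\sum_{\omega\subseteq\omega_R}\ \max_{Q\subseteq R,\ \omega_Q=\omega}d_Q,\qquad B_\omega=\sum_{\omega'\subseteq\omega}\ \max_{\omega_Q=\omega'}d_Q .$$
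The sums run over radial intervals. Thus $b_R(x)$ is a weighted count of the intervals $\omega$ for which $E_\omega$ is dense in a tube through $x$ with direction in $\tau_R$.

We have $d_R\le b_R\le B_{\omega_R}$. Both $b_R$ and $B_\omega$ increase under inclusion. Moreover,
$$b_{Q}+b_{Q'}\le b_R\quad\text{if }Q,Q'\subseteq R\text{ and }\omega_{Q}\cap\omega_{Q'}=\emptyset.\tag{5}$$
The form of $w_R$ gives $d_R(x)\le e^{20|x-y|_R/H}d_R(y)$. Hence, by (1), and for $\omega$ of level $k$,
$$b_R(x)\le e^{40|x-y|_R/H}b_R(y),\qquad B_\omega(x)\le e^{20\cdot2^{-k}|x-y|/H}B_\omega(y).\tag{6}$$

If $\omega_Q=\omega$ has level $k$, then
$$1_{E_\omega}*w_Q\lesssim H^2\sum_{i\ge0}2^{-8i}\,\mathcal K_{2^{i+k+1}H,\,2^k}1_{E_\omega}.$$
By (C), $\int\max_{\omega_Q=\omega}d_Q\lesssim K^{13}H^4|E_\omega|$. At each level the sets $E_\omega$ partition $E$. Therefore
$$\int B_{\omega_0}\lesssim K^{58}|E|.\tag{7}$$

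For $0\le k\le K$, the *squares of level $k$* are the squares of the grid $z+K^92^k\mathbb Z^2$. These grids are nested, and the squares grow with $k$. Choose $z$ uniformly in $[0,K^92^K]^2$. The probability that a given point lies within $2D2^k$ of a level $k$ grid line for some $k$ is $O(1/K)$.

Let $E'$ consist of the points $y\in E$ such that
$$B_{\omega_0}(y)\le K^{60}\quad\text{and}\quad\operatorname{dist}(y,\text{level }k\text{ grid lines})>2D2^k\ \text{ for all }k.\tag{8}$$
By (7), we can fix $z$ so that $|E'|\ge|E|/2$. From now on, $g$ vanishes outside $E'$ and $\|g\|_2=1$.

### 4.3. Stopping functions

For integers $m\ge0$ and cells of level $k<K$, put
$$t_{m,k}=\exp\Big(\frac{m+k/K}{10}\Big),\qquad a_R^m=1_{\{b_R\ge t_{m,k}\}}*\phi_R .$$
Put $a_R^m=0$ if $k(R)=K$, and use the convention $a^m_{R_0^\uparrow}=1$. Since $40D/H\le K^{-3}$, (6) shows that for $k=k(R)<K$,
$$\begin{aligned}a_R^m(x)>0&\ \Longrightarrow\ b_R(x)\ge e^{-K^{-3}}t_{m,k},\\ a_R^m(x)<1&\ \Longrightarrow\ b_R(x)\le e^{K^{-3}}t_{m,k}.\end{aligned}\tag{9}$$
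Increasing $m$ or $k$ multiplies $t_{m,k}$ by at least $e^{1/(10K)}$. So if $Q\subseteq R$, $m'\ge m$ and $(m',Q)\ne(m,R)$, then
$$a_Q^{m'}(x)>0\ \Longrightarrow\ a_R^m(x)=1.\tag{10}$$
In particular,
$$c_R^m:=a^m_{R^\uparrow}-a_R^m=a^m_{R^\uparrow}(1-a_R^m)\in[0,1].$$
Both $a_R^m$ and $c_R^m$ are $R$-smooth. Let $X_R^m=\{c_R^m>0\}$.

## 5. Orthogonality

**Lemma 6.** Let $\mathcal F$ be a family of cells. For $P\in\mathcal F$, let $A_P$ be a convolution operator of norm at most $2$, with kernel supported in $\{|x|_P\le D\}$. Suppose that $\|A_PA_Q^*\|$ is negligible whenever $P,Q\in\mathcal F$ are disjoint. Then for every $m$ and every $u\in L^2$,
$$\sum_{P\in\mathcal F}\|1_{X_P^m}A_Pu\|_2^2\lesssim\|u\|_2^2 .$$

*Proof.* We may assume that all levels in $\mathcal F$ have the same parity. It suffices to bound the operator matrix with entries $1_{X_P^m}A_PA_Q^*1_{X_Q^m}$. Its diagonal entries have norm at most $4$, and its entries for disjoint cells are negligible. We show that the other entries vanish.

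By symmetry, let $Q\subsetneq P$. Then $R=Q^\uparrow\subsetneq P$, by the parity assumption. For $x\in X_P^m$ and $y\in X_Q^m$, (9) gives
$$b_R(x)\le b_P(x)\le e^{K^{-3}}t_{m,k(P)},\qquad b_R(y)\ge e^{-K^{-3}}t_{m,k(P)+1}.$$
By (6), $|x-y|_R\gtrsim H/K=K^{10}$. But the kernel of $A_PA_Q^*$ is supported where $|\cdot|_R\lesssim D=K^7$. ∎

The lemma applies to $A_P=\Pi_P$ on the family of all cells. It also applies to $A_P=\Gamma_P$ on the family $\{P:\omega_P\supseteq J\}$, for any fixed nonempty interval $J$. Indeed, disjoint cells in that family have disjoint arcs.

We now single out the few radii that matter at a point $x$.

- A radial interval $\omega$ of level $k<K$ is *active at $x$* if $B_\omega\ge1/4$ throughout the level $k$ square containing $x$.
- A point is *marked at $x$* if it is an endpoint of $\omega_0$, or an endpoint of a child of an interval active at $x$.
- An interval $[p,q)$ is *marked at $x$* if $p<q$ are both marked at $x$.

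The parent of an active interval is active, since it has a larger $B_\omega$ and is tested on a smaller square. By (6), $B_\omega$ varies by a factor of at most $2$ on a square of its own level. Together with (9), this gives
$$a_R^m(x)>0\ \Longrightarrow\ \omega_R\text{ is active at }x.\tag{11}$$
At $y\in E'$, the number of active intervals is at most $4\sum_\omega B_\omega(y)\le4(K+1)B_{\omega_0}(y)$. Hence
$$\text{only }O(K^{61})\text{ points are marked at any }y\in E'.\tag{12}$$

Define
$$V_P(x)=\sup\Big(\sum_i|\Gamma_Pg_{J_i}(x)|^2\Big)^{1/2},$$
where the supremum is over families of disjoint intervals $J_i\subseteq\omega_P$ marked at $x$.

**Lemma 7.** For every $m$,
$$\sum_P\int_{X_P^m}V_P^2\lesssim(\log K)^2.$$

*Proof.* Let $J$ range over the nonempty intervals $[p,q)\subseteq\omega_0$ with endpoints in $\rho_0+4^{-K}\mathbb Z$. Put $W_J(x)=n^{-2}$ if $J$ is marked at $x$ and contains exactly $n$ points marked at $x$. Put $W_J(x)=0$ if $J$ is not marked at $x$.

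*Claim.* If $J\subseteq\omega_P$, then $W_J$ is constant on each square of level $l=\max(k(P)-1,0)$.

If $k(P)=0$, the whole set of marked points is constant on these squares. Otherwise let $\omega=\omega_P^\uparrow$. The activity of each radial interval contained in $\omega$ is constant on a square of level $l$. These intervals determine the marked points in the interior of $\omega$.

If $\omega$ is active, its endpoints are marked too, so $W_J$ is determined. If $\omega$ is inactive, so are its descendants, and no interior point of $\omega$ is marked. Since $J$ has an endpoint in that interior, $W_J=0$. This proves the claim.

Suppose $y\in E'$ and $|x-y|\le D2^{k(P)}$. By (8), $x$ and $y$ lie in the same square of level $l$. So $W_J(x)=W_J(y)$ for all $J\subseteq\omega_P$. In view of the support of the kernel of $\Gamma_P$, this has two consequences. First,
$$W_J^{1/2}\,\Gamma_Pg_J=\Gamma_P(W_J^{1/2}g_J)\qquad(J\subseteq\omega_P).$$
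Second, suppose $V_P(x)\ne0$. By (12), the points $p_0<\dots<p_n$ of $\overline{\omega_P}$ marked at $x$ number $O(K^{61})$.

Apply Lemma 4(a) to $z_i=\Gamma_Pg_{[p_0,p_i)}(x)$. We obtain
$$V_P(x)^2\lesssim\log K\sum_{J\subseteq\omega_P}|\Gamma_P(W_J^{1/2}g_J)(x)|^2 .$$
Integrate over $X_P^m$ and sum over $P$, using Lemma 6 for each fixed $J$. This gives
$$\sum_P\int_{X_P^m}V_P^2\lesssim\log K\int_{E'}|g(y)|^2\sum_{J\ni N(y)}W_J(y)\,dy .$$
For each $n$, at most $n$ marked intervals contain both $N(y)$ and exactly $n$ marked points. By (12), the inner sum is at most $\sum_{n\lesssim K^{61}}1/n\lesssim\log K$. ∎

## 6. Proof of Proposition 3

For $R\ne R_0$, let $J_R=[\sup\omega_R,\sup\omega_{R^\uparrow})$. This is the union of the siblings of $\omega_R$ lying to its right. For $p\in\mathcal G$, the interval $[\rho_0,p)$ is the disjoint union of the left siblings of the radial intervals containing $p$. Therefore
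$$\Lambda=\sum_{R\ne R_0}\langle f_R,g_{J_R}\rangle .$$
Define
$$\Lambda_m=\sum_{R\ne R_0}\langle a^m_{R^\uparrow}f_R,g_{J_R}\rangle .$$
By (8) and (9), $\Lambda_m=0$ once $e^{m/10}>2K^{60}$, which happens for some $m=O(\log K)$. So (3) follows from the two estimates
$$|\Lambda-\Lambda_0|\lesssim1,\qquad|\Lambda_m-\Lambda_{m+1}|\lesssim(\log K)^2 .\tag{13}$$

### 6.1. The first estimate

Fix a radial interval $\omega$ of level $k\ge1$. For $\omega_R=\omega$, let $F_R=(1-a^0_{R^\uparrow})f_R$. This function is negligibly close to one with spectrum in $R$.

Where $F_R\ne0$, (9) gives $d_{R^\uparrow}\le b_{R^\uparrow}\le2$. Since $v_R\lesssim w_{R^\uparrow}$, we have $1_{E_{\omega^\uparrow}}*v_R\lesssim K^{-6}$ there. Up to a negligible error, Lemma 5 gives
$$\int_{E_{\omega^\uparrow}}\Big|\sum_{\omega_R=\omega}F_R\Big|^2\lesssim K^{-2}\sum_{\omega_R=\omega}\|f_R\|_2^2 .$$
The interval $J_R$ depends only on $\omega$ and lies in $\omega^\uparrow$. Also $\sum_\omega\|g_{\omega^\uparrow}\|_2^2=4$, where $\omega$ runs over level $k$. By Cauchy–Schwarz, level $k$ contributes $O(1/K)$ to $\Lambda-\Lambda_0$. Summing over $k$ proves the first estimate in (13).

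### 6.2. Summation by parts

Fix $m$. Write $a,c,X$ for the objects with index $m$, and $\tilde a,\tilde c,\tilde X$ for those with index $m+1$.

Each $f_Q$ of level less than $K$ is the sum of the pieces belonging to its children, and $a_Q=0$ at level $K$. Telescoping gives
$$a_{R^\uparrow}f_R=\sum_{Q\subseteq R}c_Qf_Q.$$
By (10) and telescoping along the ancestors of $R$,
$$a_{R^\uparrow}-\tilde a_{R^\uparrow}=a_{R^\uparrow}(1-\tilde a_{R^\uparrow}),\qquad 1-\tilde a_{R^\uparrow}=\sum_{P\supsetneq R}\tilde c_P .$$
For $Q\subsetneq P$, the intervals $J_R$ with $Q\subseteq R\subsetneq P$ partition $[\sup\omega_Q,\sup\omega_P)$. Hence
$$\Lambda_m-\Lambda_{m+1}=\sum_{Q\subsetneq P}\big\langle\tilde c_Pc_Qf_Q,\ g_{[\sup\omega_Q,\,\sup\omega_P)}\big\rangle .$$

For $j=1,2,3$, let $Q^j$ be the child of $Q^\uparrow$ with arc $\tau_Q$ and radial interval $\omega_Q+j|\omega_Q|$, if there is one. Terms involving a nonexistent $Q^j$ are zero. The interval $[\sup\omega_Q,\sup\omega_P)$ is the disjoint union of $[\sup\omega_{Q^\uparrow},\sup\omega_P)$ and the intervals $\omega_{Q^j}$. So
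$$\Lambda_m-\Lambda_{m+1}=\Sigma_0+\sum_{j=1}^3(\Sigma_j+\Sigma_j'),$$
where
$$\begin{aligned}
\Sigma_0&=\sum_{Q\subsetneq P}\big\langle\tilde c_Pc_Qf_Q,\ g_{[\sup\omega_{Q^\uparrow},\,\sup\omega_P)}\big\rangle,\\
\Sigma_j&=\sum_{Q\subsetneq P}\big\langle\tilde c_Pa_{Q^j}c_Qf_Q,\ g_{\omega_{Q^j}}\big\rangle,\\
\Sigma_j'&=\sum_{Q\ne R_0}\big\langle(1-\tilde a_{Q^\uparrow})(1-a_{Q^j})c_Qf_Q,\ g_{\omega_{Q^j}}\big\rangle .
\end{aligned}$$
Since $f$ has spectrum in $Z$, we have $f_Q\approx\Pi_Qf$. Lemma 6 therefore gives
$$\sum_Q\|c_Qf_Q\|_2^2\lesssim1.\tag{14}$$

### 6.3. The terms $\Sigma'_j$

The coefficient of $f_Q$ is $Q$-smooth, and $\Gamma_Q=\Gamma_{Q^j}$. By (4), we may replace $g_{\omega_{Q^j}}$ by $\Gamma_{Q^j}g_{\omega_{Q^j}}$ at negligible cost.

The coefficient vanishes outside $X_{Q^j}$, because $(1-a_{Q^j})c_Q\le c_{Q^j}$. On $X_{Q^j}$ we have $a_{Q^\uparrow}>0$, so $\omega_{Q^j}$ is marked by (11). Thus $|\Gamma_{Q^j}g_{\omega_{Q^j}}|\le V_{Q^j}$ there. Cauchy–Schwarz, (14) and Lemma 7 give $|\Sigma_j'|\lesssim\log K$.

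### 6.4. The terms $\Sigma_0,\dots,\Sigma_3$

Each of these has the form $\sum_{Q\subsetneq P}\langle\tilde c_Pu_Q,g_{J(P,Q)}\rangle$, where $u_Q$ is $c_Qf_Q$ or $a_{Q^j}c_Qf_Q$. By (4), up to a negligible error it equals
$$\sum_{k(P)<K}\int\tilde c_P(x)\sum_{Q\subsetneq P}u_Q(x)\,\overline{\Gamma_Pg_{J(P,Q)}(x)}\,dx.\tag{15}$$

Fix $P$ with $k(P)<K$, and fix $x\in\tilde X_P$. By (9), $b_P(x)\le e^{(m+2)/10}$. Every $R\subseteq P$ with $a_R(x)>0$ has $b_R(x)\ge e^{m/10-K^{-3}}$. Since $2e^{-K^{-3}}>e^{1/5}$, (5) shows that no two such cells have disjoint radial intervals.

If there is no such cell, the inner sum in (15) vanishes. Otherwise, by (10), the radial intervals of these cells form a single chain
$$\omega_P=\omega(k(P))\supset\omega(k(P)+1)\supset\dots\supset\omega(k_1),$$
where $\omega(k)$ has level $k$. By (11), all their endpoints are marked at $x$.

Suppose that $Q\subsetneq P$ has level $k$ and $u_Q(x)\ne0$. Then $J(P,Q)$ depends only on $k$:

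- For $\Sigma_0$, we have $a_{Q^\uparrow}(x)>0$. So $k\le k_1+1$ and $J(P,Q)=[\sup\omega(k-1),\sup\omega_P)$.
- For $\Sigma_j$ with $j\ge1$, we have $a_{Q^j}(x)>0$. So $k\le k_1$ and $J(P,Q)=\omega(k)$.

For $k>k(P)$ in the indicated range, call this interval $J_k$ and put $z_k=\Gamma_Pg_{J_k}(x)$. Put $z_k=0$ for all other $k\in\{0,\dots,K\}$.

The $J_k$ form a monotone sequence of marked or empty subintervals of $\omega_P$. Along any subsequence, the successive set differences are disjoint, and each consists of at most two marked intervals. Hence $\|z\|_V\lesssim V_P(x)$.

For $I\in\mathcal D_K$ with $\min I>k(P)$, put
$$U_{P,I}=\sum_{Q\subsetneq P,\ k(Q)\in I}u_Q .$$
By Lemma 4(b), the modulus of the inner sum in (15) is at most a constant times
$$(\log K)^{1/2}\,V_P(x)\Big(\sum_{I:\ \min I>k(P)}|U_{P,I}(x)|^2\Big)^{1/2}.\tag{16}$$

It remains to estimate the last factor. Fix $I\in\mathcal D_K$ with $\min I\ge1$, and let $U_I=\sum_{k(Q)\in I}u_Q$. The function $u_Q$ vanishes outside $X_Q$, and $u_Q\approx\Pi_Q^*u_Q$ by (4). Up to a negligible error, the adjoint form of Lemma 6 gives
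$$\|U_I\|_2^2\lesssim\sum_{k(Q)\in I}\|u_Q\|_2^2 .$$

Now let $k(P)<\min I$. A cell $Q$ with $k(Q)\in I$ is either contained in $P$ or disjoint from it. In the first case $\Pi_Pu_Q\approx u_Q$, and in the second $\Pi_Pu_Q\approx0$. Thus $U_{P,I}\approx\Pi_PU_I$. Lemma 6, now with index $m+1$, gives
$$\sum_{P:\ k(P)<\min I}\int_{\tilde X_P}|U_{P,I}|^2\lesssim\sum_{k(Q)\in I}\|u_Q\|_2^2,$$
again up to a negligible error.

Each level belongs to $O(\log K)$ blocks, and $|u_Q|\le|c_Qf_Q|$. Summing over $I$ and using (14), we get
$$\sum_P\int_{\tilde X_P}\ \sum_{I:\ \min I>k(P)}|U_{P,I}|^2\lesssim\log K.\tag{17}$$

Insert (16) into (15), and apply Cauchy–Schwarz with Lemma 7 and (17). For $j=0,\dots,3$ we obtain
$$|\Sigma_j|\lesssim(\log K)^{1/2}\cdot\log K\cdot(\log K)^{1/2}=(\log K)^2 .$$
This proves (13), and with it Proposition 3 and Theorem 1. ∎

## 7. Proof of Theorem 2

Let $\Omega$ be $\mathbb T^2$ in the periodic case, and any unit square in the Euclidean case. We first show that if $f$ has spectrum in $\{|\xi|<\lambda\}$, with $\lambda\ge100$, then
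$$\Big\|\sup_{r>0}|S_rf|\Big\|_{L^{2,\infty}(\Omega)}\lesssim(\log\log\lambda)^3\|f\|_2.\tag{18}$$

On $\mathbb R^2$, apply Theorem 1 to $\mathcal E=\{n/\lambda:1\le n\le\lambda^2\}$, with $M=\lambda^2$. For each $r\le\lambda$ there is $r'\in\mathcal E\cup\{0\}$ with $0\le r-r'<1/\lambda$. The annulus between these radii has area at most $2\pi$. So $\|S_rf-S_{r'}f\|_\infty\lesssim\|f\|_2$, and (18) follows.

On $\mathbb T^2$, every partial sum occurs at a radius in $\mathcal E=\{\sqrt{n+1/2}:0\le n\le\lambda^2\}$. This set satisfies the hypothesis of Theorem 1 with $M=O(\lambda^2)$. Let $\psi$ be a Schwartz function with compact spectrum and $|\psi|\ge1$ on $[0,1]^2$. For an integer $L$, put $F(x)=f(x)\psi(x/L)$ on $\mathbb R^2$. Then $\|F\|_{L^2(\mathbb R^2)}\lesssim L\|f\|_{L^2(\mathbb T^2)}$.

No circle with radius in $\mathcal E$ contains a lattice point. So for large $L$,
$$S_rF(x)=\psi(x/L)\,S_rf(x)\qquad(r\in\mathcal E).$$
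Apply Theorem 1 to $F$ and restrict to $[0,L]^2$. Periodicity gives (18).

Now let $f\in L^2$ be arbitrary. Put $\lambda_0=0$, and for $j\ge1$ put
$$\lambda_j=\exp\exp(2^j),\qquad f_j=S_{\lambda_j}f-S_{\lambda_{j-1}}f,\qquad F_j=\sup_r|S_rf_j| .$$
By (18),
$$|\{x\in\Omega:F_j(x)>\alpha\}|\lesssim\alpha^{-2}\,64^j\|f_j\|_2^2.\tag{19}$$

(a) Take $\alpha=\varepsilon8^j$ in (19), for arbitrary $\varepsilon>0$. The Borel–Cantelli lemma gives $F_j=o(8^j)$ a.e. For $j\ge2$ and $\lambda_{j-1}\le r<\lambda_j$, we have $\log\log r\ge2^{j-1}$ and
$$|S_rf|\le\sum_{i\le j}F_i=o(8^j).$$
This proves (a).

(b) The hypothesis gives $\sum_j64^j\|f_j\|_2^2<\infty$. Then $\sum_j\|f_j\|_2<\infty$, so $S_{\lambda_j}f\to f$ a.e. Taking $\alpha=\varepsilon$ in (19) shows that $F_j\to0$ a.e. Finally, $|S_rf-S_{\lambda_{j-1}}f|\le F_j$ for $\lambda_{j-1}\le r<\lambda_j$. Hence $S_rf\to f$ a.e. ∎
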